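\documentclass[11pt]{amsart}
\usepackage{amssymb}
\title{A Mirror Theorem and Wall-Crossing for Non-Abelian Landau--Ginzburg Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\age}{age}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{itheorem}{Theorem}
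\newtheorem{icorollary}[itheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We construct weighted Fan--Jarvis--Ruan--Witten invariants for an arbitrary non-degenerate quasi-homogeneous polynomial $W$ on a vector space $V$ and an arbitrary finite symmetry group $G$, which need not be abelian. We prove a wall-crossing formula for them in every genus. The $I$-function governing the wall-crossing is obtained from the equivariant $J$-function of $[V/G]$ by setting the equivariant parameter equal to a multiple of the loop parameter. In genus zero this gives a mirror theorem for every pair $(W,G)$, with no concavity hypothesis, and the $I$-function is computable from the character table of $G$ and the representation $V$. For symmetric groups we give it explicitly.
\end{abstract}

\maketitle
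\tableofcontents

\section*{Introduction}

Let $W$ be a polynomial on $V=\C^N$ which is quasi-homogeneous of degree $d$ for coprime positive weights $w_1,\dots,w_N$, and whose critical locus is the origin. Put $q_j:=w_j/d$ and $q:=\sum q_j$. Let $\C^*_R\subset GL(V)$ be the torus with weights $w_j$, and let $J:=\operatorname{diag}(e^{2\pi i q_j})$. Throughout, $G\subset GL(V)$ is \emph{any} finite group which preserves $W$, commutes with $\C^*_R$ and contains $J$. The narrow Fan--Jarvis--Ruan--Witten (FJRW) invariants of $(W,G)$ were defined for diagonal groups in \cite{FJR1,CLL} and in general in \cite{FJR2}.

For Fermat polynomials and diagonal groups the theory is well developed. Genus zero mirror theorems were proved in \cite{CR,CIR}. Ross and Ruan \cite{RR} explained them by wall-crossing, using moduli spaces in which light marked points may collide. Zhou \cite{Zh} and Clader--Janda--Ruan \cite{CJR} extended the wall-crossing to all genera. Proofs of the all-genus Landau--Ginzburg/Calabi--Yau correspondence for the quintic have recently appeared \cite{CCF,GJR}, and \cite{CCF} also states it for Fermat hypersurfaces and their diagonal quotients. Beyond the Fermat case, Gu\'er\'e \cite{Gu} proved a mirror theorem for chain polynomials, where concavity fails.

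All of these results concern abelian groups. For non-abelian groups, mirror symmetry has been studied on the level of state spaces \cite{EG,PWW}, but we know of no $I$-function and no weighted theory. The difficulty is that branch points of a non-abelian cover cannot simply be merged. The cover has moduli which survive when the points approach one another.

In this paper we do not merge them. The curve keeps its rational tails and the light points stay distinct. We change only the line bundle whose roots are taken, replacing the log canonical bundle by its pull-back from the curve in which the tails have been contracted. On a tail the spin structure then becomes an ordinary $G$-cover, the potential drops out, and what remains is a Hurwitz--Hodge class.

\subsection*{Statement of Results}

For $g\in G$, diagonalize $g$ together with $\C^*_R$ and write its eigenvalues as $e^{2\pi i\theta_j(g)}$ with $0\le\theta_j(g)<1$. Put $\age(g):=\sum\theta_j(g)$, and let $Z(g)$ be the centralizer of $g$. We call $g$ \emph{narrow} if $V^g=0$. Let $H_G$ be the $\Q$-vector space with basis $\one_g$ indexed by all conjugacy classes. Let $H$ be the narrow state space, with basis $\phi_h$ indexed by the narrow classes. We set $\phi_h:=0$ if $h$ is not narrow.

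Let $\cJ_V(\bu,z)$ be the large $J$-function of $[V/G]$, equivariant for $\C^*_R$ with parameter $\lambda$; see \eqref{eq:JV}. We allow its input $\bu$ to depend polynomially on $\lambda$ and on one more parameter $s$. Define a $\Q[z^{\pm1}]$-linear map $\sigma$ by
\begin{equation}\label{eq:sigma}
\sigma\big(s^k\lambda^a\one_g\big):=\big((k+1)z\big)^a\Bigg(\prod_{j=1}^N\ \prod_{\substack{0<b<(k+1)q_j+\theta_j(g)\\ b\equiv(k+1)q_j+\theta_j(g)\bmod \Z}}bz\Bigg)\phi_{J^{k+1}g}
\end{equation}
for $k\ge-1$ and $a\geq 0$. The \emph{big $I$-function} of $(W,G)$ is
\[
\bI(\bu,z):=\sigma\,\cJ_V(\bu,z).
\]
It does not involve $W$. By \cite{JK,Ts,ZJ}, each of its coefficients can be computed in finitely many steps from the character table of $G$ and the numbers $q_j$, $\theta_j(g)$. Let $\cL$ be the Lagrangian cone of the narrow FJRW theory of $(W,G)$.

\begin{itheorem}[Theorem \ref{thm:mirror}]\label{i1}
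For every pair $(W,G)$, the series $\bI(\bu,-z)$ lies on $\cL$.
\end{itheorem}

The same data determine the tangent spaces of $\cL$ at these points, and hence all two-point functions with narrow insertions. Let $\partial_{h,b}$ denote the derivative in the direction $\psi^b\one_h$.

\begin{itheorem}[Theorem \ref{thm:mirror}]\label{i2}
The series $\sigma(s^{-1}\partial_{h,b}\cJ_V)(\bu,-z)$, for $h$ narrow and $b\ge0$, form a topological basis of the tangent space of $\cL$ at $\bI(\bu,-z)$.
\end{itheorem}

Both statements come from a wall-crossing formula. Let $\cF_\gamma(\bt)$ be the narrow FJRW potential in genus $\gamma$, and let $\cF^0_\gamma(\bt,\bu)$ be the weighted potential constructed in Section \ref{sec:theory}. Put $\mu(\bu,z):=[\bI(\bu,z)]_+-z\phi_J$, where $[\ ]_+$ is the polynomial part in $z$.

\begin{itheorem}[Theorem \ref{thm:wall}]\label{i3}
For every pair $(W,G)$ and every $\gamma\ge1$,
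\[
\cF^0_\gamma(\bt,\bu)=\cF_\gamma\big(\bt+\mu(\bu,-\psi)\big).
\]
For $\gamma=0$ this holds modulo terms of degree at most one in $\bt$.
\end{itheorem}

Restricting to insertions of degree at most one gives a mirror theorem of the classical form. Put
\begin{equation}\label{eq:smallI}
I(t,u,z):=\sigma\Big(e^{ts/z}\,\cJ_V\Big(\sum_{\age(g)\le1}u^g\one_g,\,z\Big)\Big),
\end{equation}
where $t=0$ if $q>1$. Let $\cJ_W$ be the FJRW $J$-function.

\begin{icorollary}[Corollary \ref{cor:small}]\label{i4}
If $W$ has no quadratic terms, then $I=I_0z\phi_J+I_1+O(z^{-1})$ and
\[
\frac{I(t,u,z)}{I_0(t,u)}=\cJ_W(\eta,z),\qquad \eta:=\frac{I_1}{I_0}.
\]
\end{icorollary}

For $G=\langle J\rangle\times S_N$, Theorem \ref{thm:sym} gives the $I$-function in the directions of $s$ and of the transpositions by an explicit three-term recursion, for every $N$.

These results have the following limits. Call a narrow class $h$ \emph{positive} if $\theta_j(h)\ge q_j$ for all $j$. Then $\sigma(\one_{J^{-1}h})=\phi_h$. If all narrow classes are positive, as they are in \cite{RR}, Theorem \ref{i1} determines the whole of $\cL$. Otherwise Theorems \ref{i1} and \ref{i2} determine the first and second derivatives of $\cF_0$ along a formal submanifold tangent to the positive classes, and we do not obtain all narrow invariants. We also do not treat broad insertions. The submanifold does leave the span of the positive classes. For example, take the Fermat quintic, $G=\langle J\rangle\times A_5$ and $g=(12)(34)$. Then $\eta$ contains the term $\frac1{200}t^2u^g\phi_{J^3g}$, and $J^3g$ has two exponents equal to $\frac1{10}$.

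The closest precedent for Theorem \ref{i1} is the work of Lee--Priddis--Shoemaker \cite{LPS}, who related FJRW theory to the Gromov--Witten theory of $[V/G]$ for Fermat $W$ and diagonal $G$ using quantum Serre duality. Iritani and Koto \cite{IK} use a substitution into an equivariant $J$-function, similar to \eqref{eq:smallI}, for projective bundles. The master space in our proof is Zhou's \cite{Zh}.

\subsection*{Plan of the Paper}

Section \ref{sec:theory} defines the weighted theory. It also proves a comparison lemma for Witten classes, which replaces concavity. Section \ref{sec:proof} proves Theorems \ref{i1}--\ref{i3} by a single localization. Section \ref{sec:appl} contains the applications.

\section{Weighted Landau--Ginzburg Theory for an Arbitrary Group}\label{sec:theory}

Cohomology has rational coefficients, and $\psi$-classes are those of coarse curves. Sums over group elements run over conjugacy classes.

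\subsection{Moduli Spaces}

Let $\Gamma:=G\cdot\C^*_R$, and define $\zeta:\Gamma\to\C^*$ by $W(ax)=\zeta(a)W(x)$. The kernel of $\zeta$ is $G$.

\begin{definition}
Let $C\to S$ be a projective family of pointed nodal curves and $T$ a line bundle on $C$. A \emph{$T$-structure} consists of a balanced twisted curve with coarse space $C$, a principal $\Gamma$-bundle $P$ on it with representable classifying map, and an isomorphism $\zeta_*P\cong T$. We write $\cR(T)\to S$ for the stack of $T$-structures, $\pi$ for the projection from the curve, and $\cV:=P\times_\Gamma V$.
\end{definition}

A $T$-structure is a twisted stable section of the \'etale gerbe $C\times_{B\C^*}B\Gamma\to C$. Hence $\cR(T)$ is proper and quasi-finite over $S$ \cite{AV}. It is \'etale over the stack of twisted curves with coarse space $C$, so it is flat over $S$ (cf.\ \cite{ACV}). Where $T$ is trivialized, a $T$-structure is a $G$-cover. In particular each marking has a \emph{monodromy} $g$, which is a conjugacy class of $G$. Our convention is that local sections of $\cV$ vanish along the $j$-th eigenline to an order in $\theta_j(g)+\Z_{\ge0}$, measured in a coarse coordinate.

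Suppose that $S$ is smooth and that $C$ is the union of two families $C_1,C_2$ meeting at a node. Then restriction to the two pieces pushes the fundamental cycle of $\cR(T)$ forward to
\begin{equation}\label{eq:glue}
\sum_h|Z(h)|\,[\cR(T|_{C_1})_h]\times[\cR(T|_{C_2})_{h^{-1}}],
\end{equation}
where the subscript is the monodromy at the node. Since $T$ is trivial near the node, this is the usual count for $G$-covers \cite{JK}: there are $|Z(h)|$ gluings, and the ghost automorphisms of the node cancel against the multiplicity.

Now fix $\gamma,m,n$ with $2\gamma-2+m\ge0$ and $2\gamma-2+m+n>0$. Let $C$ be the universal curve over $\M_{\gamma,m+n}$, with \emph{heavy} markings $x_1,\dots,x_m$ and \emph{light} markings $y_1,\dots,y_n$. Let $c:C\to C'$ be Hassett's reduction \cite{Ha} for infinitesimal weights on the light markings. It contracts the rational tails that carry no heavy marking. Given integers $k_j\ge0$, called \emph{twists}, put
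\begin{equation}\label{eq:T}
T:=c^*\omega_{C'}\Big(\sum_ic(x_i)-\sum_jk_j\,c(y_j)\Big).
\end{equation}

\begin{definition}
The \emph{weighted moduli space} $\cR_{\gamma,m|n}$ is the open and closed part of $\cR(T)$ with prescribed narrow monodromies at the $x_i$ and prescribed arbitrary monodromies at the $y_j$. We also allow at most one light marking, called \emph{exceptional}, to have twist $-1$, provided that its monodromy is narrow.
\end{definition}

For $n=0$ this is the moduli space of FJRW theory. If $G=\langle J\rangle$ and the light monodromies are trivial, the $T$-structures are pull-backs of the twisted spin structures of \cite{RR}. In all cases, pull-back of logarithmic differentials gives a homomorphism
\begin{equation}\label{eq:iota}
\iota:T\longrightarrow\omega_C\Big(\sum p\Big),
\end{equation}
where $p$ runs over the heavy and exceptional markings. It is nonzero on every component not contracted by $c$, but it may vanish on the others.

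\subsection{The Witten Class}

Consider any family of $T$-structures over a separated Deligne--Mumford stack $S$, together with a homomorphism \eqref{eq:iota} for some set of markings $p$, called \emph{poles}. We assume that all poles are narrow with at most one exception $p_0$, at which $\iota$ is an isomorphism. Let $E$ be the invariant part of $\cV|_{p_0}$, and put $E=0$ if there is no exception. Locally $E\cong V^h$, where $h$ is the monodromy at $p_0$, and $W$ induces a function $W_E$ on $E$.

For a local section $x$ of $\cV$, we regard $W(x)$ as a differential by means of $\iota$. Sections vanish at narrow markings, so $W(x)$ can have a pole only at $p_0$, with residue $W_E(\ev x)$. If $x$ is a global section on a fibre and $\ev x=0$, then $dW(x)$ is a homomorphism $\cV\to\omega_C$. It therefore defines a functional on $H^1(\cV)$. We call the family \emph{non-degenerate} if this functional is nonzero for all such $x\neq0$.

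\begin{lemma}\label{lem:nondeg}
Suppose that $T$ is pulled back along a map $c$ which contracts only rational tails, and that $\iota$ is nonzero on every component not contracted by $c$. Then the family is non-degenerate.
\end{lemma}

\begin{proof}
If the functional vanishes, so does the homomorphism $dW(x)$, by Serre duality. The only critical point of $W$ is the origin, so $x$ vanishes on the components that are not contracted. On a contracted tail $T$ is trivial, so $\cV$ is trivialized by a finite \'etale cover. There $x$ is locally constant, and it vanishes over the attaching node. Hence $x=0$.
\end{proof}

A \emph{model} is a complex $\beta:A\to B$ of topological vector bundles on $S$ representing $R\pi_*\cV$, with a linear map $\ev:A\to E$ representing the evaluation. Models exist because $\pi$ is projective. By partitions of unity, morphisms in the derived category are represented by continuous chain maps, uniquely up to homotopy. A continuous fibre-preserving map $\alpha:A\to B^\vee$ is called \emph{admissible} if
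\begin{enumerate}
\item[(i)] $\langle\alpha(x),\beta x\rangle=W_E(\ev x)$ for all $x$, and
\item[(ii)] $\alpha(x)$ is the functional $dW(x)$ whenever $\beta x=0$ and $\ev x=0$.
\end{enumerate}

\begin{lemma}\label{lem:alpha}
For every model, the admissible maps form a non-empty convex set.
\end{lemma}

\begin{proof}
Convexity is clear, so by partitions of unity we may work locally on $S$. Choose a divisor $D$, supported on sections through smooth unmarked points, with $H^1(\cV(D))=0$. First take $A=\pi_*\cV(D)$ and $B=\pi_*(\cV(D)|_D)$. Trivialize $\cV$ near $D$ and regard elements of $B$ as principal parts. Put
\[
\langle\alpha(x),y\rangle:=-\Res_D\int_0^1dW(x-\tau\beta x)(y)\,d\tau .
\]
Since $x-\beta x$ is regular along $D$, we get $\langle\alpha(x),\beta x\rangle=-\Res_DW(x)$. By the residue theorem this is (i). Property (ii) is the residue formula for Serre duality, whose sign we fix by this formula.

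Any other model $(\beta',\ev')$ has a chain equivalence $f$ to this one, with $\ev'=\ev\circ f+\chi\circ\beta'$ for some $\chi:B'\to E$. Then
\[
\alpha'(x):=f^*\alpha(fx)+\chi^*\int_0^1dW_E(\ev fx+\tau\chi\beta'x)\,d\tau
\]
is admissible.
\end{proof}

Fix Hermitian metrics, and write $\alpha^\sharp$ for the vector dual to a covector $\alpha$. Suppose that the family is non-degenerate and that $E=0$. By (i), $\beta x$ and $\alpha(x)^\sharp$ are orthogonal. By (ii), the section $\beta+\alpha^\sharp$ of $B$ over the total space of $A$ therefore vanishes only on the zero section $S$. So it has a relative Euler class in $H^*(A,A\setminus S)$.

\begin{definition}
The \emph{Witten class} $w\in H^{2(\rk B-\rk A)}(S)$ is $(-1)^{\rk B-\rk A}$ times the class corresponding to this Euler class under the Thom isomorphism.
\end{definition}

By convexity, $w$ is independent of $\alpha$ and of the metric. It is also independent of the model. Indeed, two models become isomorphic after adding complexes $\mathrm{id}:U\to U$, and such a summand multiplies the Euler class by the Thom class of $U$. The class $w$ commutes with base change. If $H^0(\cV)=0$ on all fibres, then $w=e((R^1\pi_*\cV)^\vee)$.

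\begin{remark}
This is the usual narrow virtual class, written as a finite-dimensional form of Witten's equation \cite{Wi}; compare \cite{PV}. As $\tau\to\infty$, the graph of $\tau\beta$ degenerates inside the kernel of $\alpha$ to the normal cone of $\{\beta=0\}$. So up to the sign, $w\cap[S]$ is the intersection of that cone with the section $-\alpha^\sharp$. By \cite[Appendix]{KL}, this is the homology class of the cosection-localized cycle used in \cite{CLL,FJR2}.
\end{remark}

The next lemma replaces concavity in our argument. Its second case extends the Ramond vanishing of Polishchuk \cite{Po} to all pairs $(W,G)$.

\begin{lemma}[Comparison]\label{lem:compare}
Let $(\beta,\ev)$ be a model of a non-degenerate family. Suppose that a second family over $S$, all of whose poles are narrow, has a model
\[
(\beta,\ev,\varrho):A\longrightarrow B\oplus E\oplus U
\]
in which its functionals $dW(x)$ are those of the first family, pulled back from $B$. Then the Witten class of the second family is $e(U^\vee)\,w$ if $E=0$, and it is zero if $E\ne0$.
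\end{lemma}

\begin{proof}
Let $\alpha$ be admissible for the first family. Put $\xi(v):=\int_0^1dW_E(\tau v)\,d\tau$, so that $\langle\xi(v),v\rangle=W_E(v)$ and $\xi(0)=0$. Then $(\alpha,-\xi\circ\ev,0)$ is admissible for the second family. By (i),
\begin{equation}\label{eq:neg}
\beta x+\alpha(x)^\sharp=0\quad\Longrightarrow\quad W_E(\ev x)=-|\alpha(x)|^2\le0 .
\end{equation}
Consider the sections
\[
\big(\beta+\alpha^\sharp,\ \ev-\tau(\xi\circ\ev)^\sharp,\ \tau\varrho\big),\qquad 0\le\tau\le1 .
\]
At a zero we have $|\ev x|^2=\tau W_E(\ev x)\le0$. So $\ev x=0$, and \eqref{eq:neg} gives $\alpha(x)=0$ and $\beta x=0$. By non-degeneracy, $x=0$. The Witten class of the second family is therefore computed by the section $(\beta+\alpha^\sharp,\ev,0)$. This proves the lemma when $E=0$.

Let $E\ne0$. For $v\in V^h$ the covector $dW(v)$ is $h$-invariant, so it is determined by its restriction to $V^h$. Hence $W|_{V^h}\ne0$. Rescaling a vector by $\C^*_R$, we obtain a path $v(\tau)$ in $V^h$ with $v(0)=0$ and $W(v(\tau))=\tau$. After passing to a finite \'etale cover of $S$ we may assume that $(E,W_E)$ is constant. By \eqref{eq:neg}, the section $(\beta+\alpha^\sharp,\ev-v(\tau),0)$ has no zeros for $\tau>0$. So the relative Euler class vanishes.
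\end{proof}

\subsection{Invariants and Generating Functions}

A \emph{light insertion} is a monomial $e_j=s^{k_j}\lambda^{a_j}\psi^{b_j}\one_{g_j}$. It prescribes the twist $k_j$ and the monodromy $g_j$ at $y_j$. Using Lemma \ref{lem:nondeg}, we define
\begin{multline*}
\big\langle\phi_{h_1}\psi^{l_1},\dots,\phi_{h_m}\psi^{l_m}\,\big|\,e_1,\dots,e_n\big\rangle_\gamma\\
:=\int_{\cR_{\gamma,m|n}}w\,\prod_i\psi_{x_i}^{l_i}\prod_j\big(-c_1(T|_{y_j})\big)^{a_j}\psi_{y_j}^{b_j},
\end{multline*}
where $h_i$ is the monodromy at $x_i$. For $n=0$ these are the FJRW invariants. The pairing on $H$ is given by $(\phi_h,\phi_{h^{-1}})=1/|Z(h)|$, all other products being zero, and $\phi^h$ denotes the dual basis. For $G=\langle J\rangle$, the genus zero invariants and the pairing are both $1/d$ times those of \cite{RR}, which does not affect the cone.

Let $\bt\in H[\psi]$ and $\bu\in H_G[s,\lambda,\psi]$ have formal variables as coefficients, and put
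\[
\cF^0_\gamma(\bt,\bu):=\sum_{m,n}\frac1{m!\,n!}\langle\bt^m\,|\,\bu^n\rangle_\gamma,\qquad \cF_\gamma(\bt):=\cF^0_\gamma(\bt,0).
\]
The cone $\cL\subset H((z^{-1}))$ is the graph of $d\cF_0$ after the dilaton shift. In other words, it is parametrized by $\cJ_W(\bt,-z)$, where
\[
\cJ_W(\bt,z):=z\phi_J+\bt(-z)+\sum_{m\ge2}\sum_h\frac{\phi^h}{m!}\Big\langle\frac{\phi_h}{z-\psi},\bt^m\Big\rangle_0 .
\]

We now define $\cJ_V$. Consider the space $\M_{0,n+1}(BG)$ of twisted $G$-covers \cite{ACV}, with last marking $\star$. The sheaf $\cV(-\star)$ of sections vanishing at $\star$ has no global sections on any fibre. So $\bE:=(R^1\pi_*\cV(-\star))^\vee$ is a vector bundle, graded by the charges. Let $e_\lambda(\bE)$ be the product of the factors $q_j\lambda+\ell$, where $\ell$ runs over the Chern roots of $\bE$ and $q_j$ is the charge of $\ell$. Put
\begin{equation}\label{eq:JV}
\cJ_V(\bu,z):=z\one_1+\bu(-z)+\sum_{n\ge2}\sum_g\frac{|Z(g)|\,\one_g}{n!}\int\frac{e_\lambda(\bE)\,\bu(\psi_1)\cdots\bu(\psi_n)}{z-\psi_\star}.
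\end{equation}
The integral is over the part of $\M_{0,n+1}(BG)$ with monodromy $g^{-1}$ at $\star$, and the insertions prescribe the other monodromies $g_i$. By Riemann--Roch, $\rk\bE=\sum\age(g_i)-\age(g)$. It follows that $\cJ_V$ is the equivariant large $J$-function of $[V/G]$ for the weights $-q_j\lambda$, up to the rescaling $\one_g\mapsto e^{\pi i\age(g)}\one_g$.

\subsection{The Wall-Crossing Formula}

Recall that $\bI=\sigma\cJ_V$ and $\mu=[\bI]_+-z\phi_J$.

\begin{theorem}\label{thm:wall}
For $\gamma\ge1$ we have $\cF^0_\gamma(\bt,\bu)=\cF_\gamma(\bt+\mu(\bu,-\psi))$. For $\gamma=0$ the same holds modulo terms of degree at most one in $\bt$.
\end{theorem}

\begin{theorem}\label{thm:mirror}
We have
\[
\bI(\bu,z)=\cJ_W\big(\mu(\bu,-\psi),z\big).
\]
For $h$ narrow and $b\geq0$, the series $\sigma(s^{-1}\partial_{h,b}\cJ_V)$ is the derivative of $\cJ_W$ at the point $\mu(\bu,-\psi)$ in a direction of the form $\phi_h\psi^b+O(\bu)$.
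\end{theorem}

\section{Proof of Wall-Crossing}\label{sec:proof}

Fix light insertions $e_1,\dots,e_n$, at most one of which is exceptional. For a non-empty subset $K\subset[n]:=\{1,\dots,n\}$, let $\bI_K(z)\in H[z^{\pm1}]$ be the part of $\bI$ which is multilinear in the $e_j$ with $j\in K$. Thus $\bI_{\{j\}}=\sigma(e_j|_{\psi=-z})$, and for $|K|\ge2$
\[
\bI_K(z)=\sum_g|Z(g)|\,\sigma\Big(\one_g\int\frac{e_\lambda(\bE)\prod_{j\in K}e_j(\psi_j)}{z-\psi_\star}\Big).
\]
Let $\mu_K\in H[\psi]$ be obtained from $[\bI_K(z)]_+$ by setting $z=-\psi$. We write $e_{K^c}$ for the list of the insertions $e_j$ with $j\notin K$.

\subsection{The Master Space Relation}

\begin{lemma}\label{lem:rec}
\textup{(a)} Let $\mathbf a$ be a list of $m$ heavy insertions, where $2\gamma-2+m\ge0$, and let $n\ge1$. Then
\[
\langle\mathbf a\,|\,e_1,\dots,e_n\rangle_\gamma=\sum_{1\in K\subset[n]}\langle\mathbf a,\mu_K\,|\,e_{K^c}\rangle_\gamma .
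\]
\textup{(b)} For $n\ge2$ and $l\geq 0$, the coefficient of $z^{-l-1}$ in $(\phi_h,\bI_{[n]}(z))$ is
\[
\sum_{1\in K\subsetneq[n]}\langle\phi_h\psi^l,\mu_K\,|\,e_{K^c}\rangle_0 .
\]
\end{lemma}

\begin{proof}
We treat both parts together. For (b) we take $(\gamma,m)=(0,1)$ and $\mathbf a=\phi_h\psi^l$.

\subsubsection*{Step 1: The Master Space}

Consider nodal curves $C'$ of genus $\gamma$ with smooth markings $x_1,\dots,x_m,y_1,\dots,y_n$ and a point $v\in T_{y_1}C'\cup\{\infty\}$, subject to the following conditions.
\begin{itemize}
\item Each $x_i$ is distinct from all other markings.
\item $\omega_{C'}(\sum x_i+y_1+\epsilon\sum_{j\ge2}y_j)$ is ample for all $\epsilon>0$.
\item If $v=0$, then $y_1\ne y_j$ for $j\ge2$.
\item If $v=\infty$, then $\omega_{C'}(\sum x_i+\epsilon\sum_{j\geq1} y_j)$ is ample for all $\epsilon>0$.
\end{itemize}
Zhou proves that these objects form a smooth proper Deligne--Mumford stack \cite[Section 3]{Zh}.

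Let $\cM$ parametrize such an object together with a map $c:C\to C'$ which separates the light markings. This means that $C$ has distinct smooth markings lifting those of $C'$, and that $c$ is an isomorphism apart from contracting stable rational tails to light markings. Then $\cM$ is a relative Fulton--MacPherson space \cite{FM} of the smooth locus of $C'$, so it is again smooth and proper.

Define $T$ by \eqref{eq:T}, and let $\rho:\cR\to\cM$ be the part of $\cR(T)$ with the prescribed monodromies. Let $\C^*$ act by scaling $v$, with equivariant parameter $z$. The curves and $T$-structures do not involve $v$, so they descend to the finite-dimensional approximations of the Borel construction. By Lemma \ref{lem:nondeg} we obtain an equivariant Witten class. Let $\Omega\in H^*_{\C^*}(\cM)$ be the push-forward under $\rho$ of its product with the classes prescribed by the insertions.

The integral $\int_\cM\Omega$ is a polynomial in $z$. By localization \cite{GP}, the coefficients of $z^{-1}$ in the contributions of the fixed loci therefore add up to zero. Since $\rho$ is flat, the restriction of $\Omega$ to a fixed locus can be computed on its preimage in $\cR$.

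\subsubsection*{Step 2: Fixed Loci}

The divisors $F_\infty:=\{v=\infty\}$ and $F_0:=\{v=0\}$ are fixed, with normal weights $-z$ and $z$ respectively. In case (a), the preimage of $F_\infty$ is $\cR_{\gamma,m|n}$, and $F_\infty$ contributes $-\langle\mathbf a\,|\,e_1,\dots,e_n\rangle_\gamma$ to the coefficient of $z^{-1}$. In case (b), $F_\infty$ is empty.

At any other fixed point, $C'$ has automorphisms that scale $T_{y_1}C'$. So the component $\hat C\subset C'$ containing $y_1$ is a rational curve with exactly two special points. At one of them, which we call $0$, lie the $y_j$ for $j$ in a set $K\supsetneq\{1\}$. The other, $\infty$, is a node, except that in case (b) with $K=[n]$ it is $x_1$. Call this locus $F_K$.

Over $F_K$ we have $C=C^\flat\cup\hat C\cup C_K$. Here $C_K\in\M_{0,K\cup\{\star\}}$ is attached to $0$ at $\star$. The curve $C^\flat$ is attached to $\infty$ at a point $\bullet$, and it is absent when $\infty=x_1$. The vector $v$ rigidifies $\hat C$, so $F_K$ is the product of the moduli spaces of $C^\flat$ and of $C_K$. Since $v$ is a nowhere vanishing invariant section of the weight one twist of $T_0\hat C$, we have
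\[
c_1(T_0\hat C)=-z,\qquad c_1(T_\infty\hat C)=z .
\]
The normal directions to $F_K$ smooth the nodes on $\hat C$. The normal bundle thus has Euler class $(z-\psi_\bullet)(-z-\psi_\star)$, where the first factor is omitted when $\infty=x_1$.

\subsubsection*{Step 3: The Divisor $F_0$}

Write $e_1=s^k\lambda^a\psi^b\one_g$. Over $F_0$, the curve $C'$ is the Hassett reduction in which $y_1$ is heavy. The corresponding line bundle \eqref{eq:T} is $T^+:=T((k+1)y_1)$. It agrees with $T$ away from $y_1$. This identifies $T$-structures of monodromy $g$ at $y_1$ with $T^+$-structures of monodromy $J^{k+1}g$.

Let $y$ be a coarse coordinate at $y_1$. Along the $j$-th eigenline, the local sections of the bundle $\cV^+$ of the $T^+$-structure are spanned by
\begin{equation}\label{eq:monomials}
y^{r}(dy/y)^{q_j},\qquad r\equiv(k+1)q_j+\theta_j(g)\bmod\Z,
\end{equation}
with $r\ge0$. Those of $\cV$ are spanned by the same expressions with $r\ge(k+1)q_j+\theta_j(g)$. Hence $\cV\subset\cV^+$ on the coarse curve. The quotient is filtered by the order of vanishing, and the graded piece of order $r$ has Chern roots $r\psi_{y_1}$. The piece of order zero is $E$.

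Split the quotient topologically as $E\oplus U$. A model of $\cV^+$ then gives a model of $\cV$ of the form required in Lemma \ref{lem:compare}. The functionals agree because $dW(x)$ factors through $\cV^+$. So the Witten class vanishes unless $J^{k+1}g$ is narrow. In that case it is the Witten class of $\cR_{\gamma,m+1|n-1}$ multiplied by $\prod(-r\psi_{y_1})$, where $r$ runs over the index set in \eqref{eq:sigma}. Moreover $-c_1(T|_{y_1})=-(k+1)\psi_{y_1}$. Therefore $F_0$ contributes
\[
\langle\mathbf a,\mu_{\{1\}}\,|\,e_2,\dots,e_n\rangle_\gamma
\]
to the coefficient of $z^{-1}$.

\subsubsection*{Step 4: The Tail}

On $F_K$ put $k:=\sum_{j\in K}k_j\ge-1$. We have $T|_{\hat C}=\omega_{\hat C}(\infty-k\cdot0)$. On $C_K$, the bundle $T$ is pulled back from the point $0$, so it is constant along the curve with
\begin{equation}\label{eq:weight}
-c_1(T|_{C_K})=-(k+1)z .
\end{equation}
Thus the $T$-structures on $C_K$ are $G$-covers. Let $g^{-1}$ be the monodromy at $\star$. On $\hat C$ there is exactly one $T$-structure with monodromy $g$ at $0$. Its automorphism group is $Z(g)$, and its monodromy at $\infty$ is $(J^{k+1}g)^{-1}$.

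We claim that $H^0(\hat C\cup C_K,\cV)=0$. If $k\ge0$, then $\cV|_{\hat C}$ is a sum of line bundles of degrees $-(k+1)q_j<0$, and a section on $C_K$ vanishing at $\star$ is zero. If $k=-1$, then $T$ is trivial on $\hat C\cup C_K$, and a section is zero because it vanishes at the exceptional marking. So $U:=R^1\pi_*(\cV|_{\hat C\cup C_K})$ is a vector bundle.

Suppose that $J^{k+1}g$ is narrow. Then $H^0(\hat C,\cV)=0$ for $k=-1$ as well, and we have an exact sequence
\[
0\to H^1(C_K,\cV(-\star))\to U\to H^1(\hat C,\cV)\to0 .
\]
On $C_K$, the part of $\cV$ of charge $q_j$ is the bundle associated with the $G$-cover, twisted by $T^{q_j}$. By \eqref{eq:weight}, the dual of the first term has Euler class $e_\lambda(\bE)$ evaluated at $\lambda=-(k+1)z$. The last term has a \v{C}ech basis consisting of the expressions \eqref{eq:monomials} that are regular neither at $0$ nor at $\infty$. These are the ones with $0<r<(k+1)q_j+\theta_j(g)$, and they have weights $rz$. Hence
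\begin{equation}\label{eq:tail}
e(U^\vee)\,\phi_{J^{k+1}g}=\sigma\big(s^ke_\lambda(\bE)\one_g\big)\Big|_{z\mapsto-z}.
\end{equation}
By \eqref{eq:weight}, the powers of $\lambda$ in the insertions $e_j$ with $j\in K$ undergo the same substitution.

\subsubsection*{Step 5: The Loci $F_K$}

Suppose first that $\infty$ is a node. Then $T|_{C^\flat}$ is the line bundle \eqref{eq:T} for which $\bullet$ is heavy, and the monodromy at $\bullet$ is $J^{k+1}g$. Take a model $(\beta,\ev)$ for $C^\flat$ with $p_0=\bullet$. The normalization sequence at $\infty$ gives the model $(\beta,\ev,0):A\to B\oplus E\oplus U$ for $C$. A section $x$ on $C$ vanishes on $\hat C\cup C_K$, so $dW(x)$ factors through $\cV|_{C^\flat}$. Lemma \ref{lem:compare} therefore applies. The Witten class vanishes unless $J^{k+1}g$ is narrow, and then it is $e(U^\vee)$ times the Witten class of $C^\flat$.

By \eqref{eq:glue}, each of the two nodes contributes a factor $|Z(g)|$, while $\hat C$ contributes $1/|Z(g)|$. Integrating over the covers of $C_K$ and using \eqref{eq:tail}, we find that the contribution of $F_K$ is
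\[
\Big\langle\mathbf a,\frac{\bI_K(-z)}{z-\psi}\,\Big|\,e_{K^c}\Big\rangle_\gamma .
\]
Its coefficient of $z^{-1}$ is $\langle\mathbf a,\mu_K\,|\,e_{K^c}\rangle_\gamma$. Together with Steps 2 and 3, this proves (a).

In case (b) there remains the locus $K=[n]$, where $\infty=x_1$. There $w=e(U^\vee)$ and $\psi_{x_1}=-z$. There is one node fewer, which accounts for the factor $1/|Z(h)|$ in the pairing. So the contribution is $(-z)^l(\phi_h,\bI_{[n]}(-z))$. Its coefficient of $z^{-1}$ is minus the coefficient of $z^{-l-1}$ in $(\phi_h,\bI_{[n]}(z))$. This proves (b).
\end{proof}

\subsection{Summation}

We apply Lemma \ref{lem:rec}(a) repeatedly, until no light marking is left. This gives
\[
\langle\mathbf a\,|\,e_1,\dots,e_n\rangle_\gamma=\sum\langle\mathbf a,\mu_{K_1},\dots,\mu_{K_r}\rangle_\gamma ,
\]
where the sum is over the unordered partitions of $[n]$ into non-empty sets $K_1,\dots,K_r$. When no insertion is exceptional, this is the multilinear form of Theorem \ref{thm:wall}.

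Substituting the same formula into Lemma \ref{lem:rec}(b), we obtain
\[
\bI_{[n]}(z)=\mu_{[n]}(-z)+\sum_h\phi^h\sum_{r\ge2}\Big\langle\frac{\phi_h}{z-\psi},\mu_{K_1},\dots,\mu_{K_r}\Big\rangle_0 ,
\]
where the inner sum is over the partitions with at least two blocks. This also holds for $n=1$, because $\bI_{\{1\}}$ is a polynomial in $z$. With no exceptional insertion, it is the multilinear form of the first assertion of Theorem \ref{thm:mirror}. With the exceptional insertion $s^{-1}\psi^b\one_h$, it says that $\sigma(s^{-1}\partial_{h,b}\cJ_V)$ is the derivative of $\cJ_W$ in the direction of its own polynomial part, evaluated at $z=-\psi$. Since $\sigma(s^{-1}\one_h)=\phi_h$, this direction is $\phi_h\psi^b+O(\bu)$. This proves the second assertion. \qed

\section{Applications}\label{sec:appl}

We begin with the small $I$-function \eqref{eq:smallI}. By the string equation for $[V/G]$, it equals $\bI(\bu,z)$ for $\bu=ts\one_1+\sum u^g\one_g$.

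\begin{corollary}\label{cor:small}
Suppose that $W$ has no quadratic terms. Then $I=I_0z\phi_J+I_1+O(z^{-1})$, where $I_0$ is a scalar series with constant term $1$. With $\eta:=I_1/I_0$ we have
\[
I/I_0=\cJ_W(\eta,z)\qquad\text{and}\qquad I_0^{2\gamma-2}\,\cF^0_\gamma(0,\bu)=\cF_\gamma(\eta)\quad(\gamma\ge2).
\]
\end{corollary}

\begin{proof}
Put $\deg\phi_h:=\age(h)-q$. We first show that $\deg\phi_h>0$ for narrow $h\ne J$. Use eigencoordinates for $h$ and put $a_j:=\theta_j(h)-q_j$. For a monomial $\prod x_j^{m_j}$ of $W$, the number $\sum m_j\theta_j(h)$ is a positive integer, so $\sum m_ja_j\ge0$. For $\tau>0$, let $V_\tau$ be the span of the axes with $a_j\le-\tau$. Since $dW$ has an isolated zero on $V_\tau$, at least $\dim V_\tau$ of the derivatives $\partial_iW$ are nonzero on $V_\tau$. Each such $i$ has $a_i\ge2\tau$, because $W$ has no quadratic terms. Integrating over $\tau$ gives
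\[
\sum_{a_i>0}a_i\ge2\sum_{a_j<0}|a_j| .
\]
So $\sum a_j>0$ unless all $a_j$ vanish, that is, unless $h=J$.

Now put $\deg z=\deg\lambda=1$, $\deg s=q$ and $\deg\one_g=\age(g)$. Then $\sigma$ preserves degrees. The series $I$ is homogeneous of degree one if we give $t$ and $u^g$ the non-negative degrees $1-q$ and $1-\age(g)$. Hence $z^e\phi_h$ occurs only if $e+\deg\phi_h\le1$. This gives the stated form of $I$.

It follows that $\mu(\bu,-\psi)=(1-I_0)\psi\phi_J+I_1$. Both identities now follow from Theorems \ref{thm:wall} and \ref{thm:mirror} and the dilaton equation. That equation holds for any $G$ for the usual reason. By Step 3 above, a heavy insertion $\phi_J$ has the same Witten class as a single light insertion $\one_1$, and the latter is pulled back along the map forgetting that point.
\end{proof}

In the Calabi--Yau case, the dependence on $t$ is hypergeometric for every $G$, with the same singular points as for $G=\langle J\rangle$.

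\begin{corollary}
Let $q=1$. The coefficient in $I(t,u,z)$ of each monomial in $u$ converges for $|t|^d<\prod q_j^{-w_j}$. It continues analytically along every path that avoids $t=0$ and $t^d=\prod q_j^{-w_j}$.
\end{corollary}

\begin{proof}
The corresponding coefficient of $\cJ_V$ is a finite sum $\sum_gP_g(\lambda,z)\one_g$ with $P_g$ polynomial in $\lambda$. So the coefficient of $I$ is
\[
\sum_gP_g\big(z(1+t\partial_t),z\big)\sum_{k\ge0}\frac{t^k}{k!\,z^k}\,\sigma(s^k\one_g).
\]
Split the inner sum according to $k$ modulo $d$. In each nonzero part, the ratio of consecutive terms is
\[
t^d\,\frac{\prod_j\prod_{i=0}^{w_j-1}\big((k+1)q_j+\theta_j(g)+i\big)}{(k+1)\cdots(k+d)} .
\]
Since $\sum w_j=d$, each part solves a Fuchsian hypergeometric equation with the stated singular points.
\end{proof}

We finish with the symmetric groups. Identify $H_{S_N}$ with the centre of $\Q[S_N]$, so that $\one_\nu$ is the sum of the permutations of cycle type $\nu$. Multiplication by the sum $\one_\tau$ of all transpositions decomposes as $\mathrm{Join}+\mathrm{Cut}$, where $\mathrm{Join}$ lowers the number of cycles and $\mathrm{Cut}$ raises it. Put $\mathrm D\one_\nu:=\frac1{12}\sum_i(\nu_i^3-\nu_i)\one_\nu$. Define operators $M_n(\lambda,z)$ by $M_{-1}=0$, $M_0=1$ and
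\begin{equation}\label{eq:threeterm}
(n+1)z\,M_{n+1}=M_n\Big(\mathrm{Join}+\frac\lambda d\,\mathrm{Cut}\Big)+M_{n-1}\mathrm D .
\end{equation}
Let $M_{n,\nu}(\lambda,z)$ be the coefficient of $\one_\nu$ in $M_n\one_1$.

\begin{theorem}\label{thm:sym}
Let $W$ be symmetric and homogeneous of degree $d$, for instance $W=\sum x_j^d$, and let $G=\langle J\rangle\times S_N$. Then, after replacing $z$ by $-z$, the series
\[
z\sum_{k,n\ge0}\sum_{\nu\vdash N}\frac{t^ku^n}{k!\,z^k}\,M_{n,\nu}\big((k+1)z,z\big)\Bigg(\prod_i\prod_{\substack{a\in\Z\\0<a<(k+1)\nu_i/d}}\Big(\frac{k+1}d-\frac a{\nu_i}\Big)z\Bigg)\phi_{J^{k+1}\nu}
\]
lies on $\cL$.
\end{theorem}

\begin{proof}
A cycle of length $\nu_i$ has exponents $0,1/\nu_i,\dots,(\nu_i-1)/\nu_i$, so the product is the one in \eqref{eq:sigma}. By Theorem \ref{thm:mirror} and the string equation, it suffices to prove that $\cJ_V(u\one_\tau,z)=z\sum u^nM_n\one_1$. The factor $\langle J\rangle$ cancels from \eqref{eq:JV}, so we may compute with $S_N$.

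Define an operator $M$ by letting $M\one_\nu$ be the derivative of $\cJ_V$ at $u\one_\tau$ in the direction $\one_\nu$. The string equation gives $\cJ_V=zM\one_1$. The quantum differential equation of $[V/S_N]$ gives $z\partial_uM=M\circ(\one_\tau\,*)$, where $*$ is the quantum product at $u\one_\tau$. So \eqref{eq:threeterm} follows once we show that
\begin{equation}\label{eq:product}
\one_\tau\,*=\mathrm{Join}+\frac\lambda d\,\mathrm{Cut}+u\,\mathrm D .
\end{equation}
This is the one-dimensional analogue of the known operator for $\operatorname{Sym}^N\C^2$ \cite{BG}, and we verify it directly.

The coefficient of $u^{r-1}\one_{\nu'}$ in $\one_\tau*\one_\nu$ is an integral of $e_\lambda(\bE)$ over a Hurwitz space of dimension $r-1$. This space parametrizes covers of degree $N$ with $r$ simple branch points and profiles $\nu,\nu'$ over two further points. The bundle $\bE$ differs from the Hodge bundle of the cover by a flat bundle. So the integral vanishes unless the genera of the components add up to at least $r-1$. By Riemann--Hurwitz they add up to at most $r/2$. Hence $r\le2$.

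For $r=1$, the bundle $\bE$ has rank zero for a join and rank one for a cut. This gives the first two terms of \eqref{eq:product}.

For $r=2$, one component has genus one and is totally ramified over both special points, say with degree $\nu_i$. The other components are cyclic covers of genus zero. Thus $\nu'=\nu$ and $\rk\bE=1$. The genus one component is given by an elliptic curve, a nonzero $\nu_i$-torsion point and an ordering of the two simple branch points. So its Hurwitz space has degree $2(\nu_i^2-1)$ over $\M_{1,1}$, and the Hodge class integrates to $(\nu_i^2-1)/12$. The factor $|Z(\nu)|$ and the automorphisms of the other components together contribute $\nu_i$ for each part of that size. This gives the term $u\,\mathrm D$.
\end{proof}

\begin{remark}
The smallest case gives an independent check. For $N=2$ and $d=3$, the pair is $D_4$ with its maximal diagonal group. Its FJRW theory is not concave, and it is the Saito theory of $A_5$ \cite{FJR1}. Theorem \ref{thm:sym} gives $I_0=1$ and
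\[
\eta=t\,\phi_{J^2}+u\,\phi_{J\tau}+\frac{tu}6\,\phi_{J^2\tau}+\Big(\frac{u^2}6+\frac{t^3}{54}\Big)\phi_J .
\]
Identify $\phi_{J^2\tau},\phi_{J\tau},\phi_{J^2}$ with $\kappa x,x^3,\kappa x^4$, where $\kappa^3=-2$. This matches the relation $X^3=-2Y$ in the Jacobian ring of the mirror polynomial $X^3Y+Y^2$. Then $\eta$ is exactly the vector of flat coordinates of the deformation $(x^3+\kappa tx/2+u/2)^2$ of $x^6$.
\end{remark}

\end{document}
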